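# Orthogonal periods and the metaplectic correspondence: a proof of Jacquet's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cuspidal automorphic representation of $GL_n$ over a number field has a nonzero period over some orthogonal group if and only if it is a Shimura lift from the metaplectic double cover. We prove this for all $n$, with no local hypotheses. Along the way we prove smooth transfer and the full Hecke fundamental lemma for the Jacquet–Mao relative trace formula.

## 1. Introduction

Let $k$ be a number field, $G=GL_n$, and $\tilde G$ the untwisted double cover of Kazhdan and Patterson [KP]. Let $X$ be the space of invertible symmetric matrices, with action $x\cdot g={}^tgxg$ and stabilizers $O_x$.

The *Satake parameters* of an unramified genuine representation are the values of its inducing character on the standard lifts of $\mathrm{diag}(1,\dots,\varpi^2,\dots,1)$. We call $\pi$ the *Shimura lift* of $\tilde\pi$ if their Satake parameters agree at almost all places. Jacquet [J2] conjectured the following.

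**Theorem A.** *For a cuspidal automorphic representation $\pi$ of $GL_n(\mathbb A_k)$ the following are equivalent.*

1. *There are $x\in X(k)$ and $\varphi\in\pi$ with $\int_{O_x(k)\backslash O_x(\mathbb A)}\varphi\ne0$.*
2. *$\pi$ is the Shimura lift of a genuine cuspidal representation of $\tilde G(\mathbb A)$.*

*Moreover, a genuine cuspidal $\tilde\pi$ has a cuspidal Shimura lift if and only if, for infinitely many $v$, no two of its Satake parameters at $v$ have ratio $q_v$.*

The proof rests on two local theorems. Matching of test functions is defined in §2.

**Theorem B (transfer).** *Let $F$ be a local field of characteristic $0$.*

1. *Matching test functions have equal singular orbital integrals, up to factors that satisfy a product formula.*
2. *If $F$ is nonarchimedean, every test function on either side has a match. If $F$ is archimedean, those that have a match are dense.*

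**Theorem C (fundamental lemma).** *Let $F$ be $p$-adic with $p$ odd. The images of the two basic functions under any spherical Hecke operator match.*

**Previous results.** Jacquet [J1] treated $n=2$. Mao [M] proved the fundamental lemma for $n=3$, and Chinta and Offen [CO] computed the period of an Eisenstein series on $GL_3$. For general $n$, Offen [O] proved a Fourier inversion formula on $X$. Do proved the fundamental lemma for the unit element in positive characteristic [D1]; see [D2] for transfer factors and for the passage to characteristic zero. Flicker and Kazhdan [FK] constructed the global lift under local hypotheses.

Recently Mao and Wan [MaW] proved the Hecke fundamental lemma for a different comparison, using a family of unitary Fourier transforms. They remark that their method also applies to the Jacquet–Mao fundamental lemma, but do not carry this out. To my knowledge Theorem A is new for $n\ge3$, and no proof of Theorem B or C for general $n$ has appeared. We do not prove the refined formula for the value of the period.

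**Method.** Brubaker, Buciumas and Bump [BBB] and Frechette [Fr] identify the scattering matrix of metaplectic Whittaker functionals with the $R$-matrix of a lattice model. Products of scattering matrices can then be manipulated one vertex at a time. We chain $n$ of them into a *row operator*. On orbital integrals it acts exactly as the Fourier transform on symmetric matrices does (§3), which gives Theorem B. Two rows fuse, vertex by vertex, to a generating function for the Hecke algebra (§5), which gives Theorem C.

Other ideas are borrowed as follows. Deducing transfer from a Fourier transform is due to Jacquet [J3] (see also [AG]), and using a dense transfer at infinity is due to Xue [X]. Step 3 of §3 adapts [SV, §6.3]. The use of unitary operators on $L^2(T)$ in §5 parallels [MaW].

## 2. Notation

Let $F$ be a local field of characteristic $0$ with additive character $\psi$. Additive measures are self-dual and $d^\times t=dt/|t|$. The Weil index is defined by $\int\psi(at^2)dt=\gamma(a)|2a|^{-1/2}$. Put $\mu=\gamma/\gamma(1)$, so that $\mu(ab)=\mu(a)\mu(b)(a,b)$.

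Let $T,N,N^-,K$ be the diagonal, upper unipotent, lower unipotent and standard maximal compact subgroups. Put $\delta(a)=\prod_{i<j}|a_i/a_j|$. Let $d_i$ be the $i$-th leading principal minor. For $u\in N$ or $N^-$, let $\ell(u)$ be the sum of the entries adjacent to the diagonal.

**The cover.** We use the cocycle $\sigma$ and section $s$ of [BLS]. For $n=1$ the cocycle is trivial. For $n=2$,
$$\sigma(g,g')=\Big(\frac{c(gg')}{c(g)},\frac{c(gg')}{c(g')\det g}\Big),\tag{2.1}$$
where $c(g)$ is the first nonzero entry of the bottom row. On block diagonal matrices,
$$\sigma\big(\mathrm{diag}(g_1,g_2),\mathrm{diag}(g_1',g_2')\big)=\sigma(g_1,g_1')\,\sigma(g_2,g_2')\,(\det g_1,\det g_2').$$
Thus $\sigma(a,b)=\prod_{i<j}(a_i,b_j)$ on $T$. The coordinate cocharacters $e_i$ lift by $s$ to homomorphisms, and $s(a)=e_n(a_n)\cdots e_1(a_1)$. On squares in $T$ the section is Weyl equivariant.

Unipotent subgroups lift uniquely, compatibly with conjugation, and $s(ugu')=u\,s(g)\,u'$ for $u,u'\in N$. In odd residue characteristic $K$ lifts, compatibly with $s$ on $T(\mathfrak o)$. Globally $G(k)$ lifts by $\prod_vs_v$ [T].

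**Test functions.** Let $\mathcal S_X$ consist of the Schwartz functions on $X$ on whose support $\det$ stays in a compact subset of $F^\times$. For a genuine Schwartz function $f$ on $\tilde G$ with the same support condition, put
$$W_f(g)=\int_{N^-}f(\bar ug)\psi(\ell(\bar u))\,d\bar u .$$
These form a space $\mathcal S_G$, with the quotient topology. Equivalently, $\mathcal S_G$ consists of the genuine $(N^-,\psi^{-1})$-equivariant functions with that support condition whose right derivatives decrease rapidly on $\tilde T\tilde K$. For nonarchimedean $F$, these conditions mean smooth with compact support (modulo $N^-$).

Write $\mathcal S$ for either space and $\rho$ for right translation. Let $\mathcal S^\circ$ be the subspace with compact support in the open cell $\{d_1\cdots d_n\neq0\}\cong T\times N$. The invariant measures on $X$ and $N^-\backslash G$ are $\delta^{1/2}(a)d^\times a\,du$ and $\delta(a)d^\times a\,du$. With $\nu(a)=\prod_i\mu(a_i)^{n-i}$, define
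$$\mathbf O\Phi(a)=\nu(a)\delta^{1/4}(a)\int_N\Phi(a\cdot u)\psi(2\ell(u))\,du,\qquad \mathbf OW(a)=\delta^{1/2}(a)\int_NW(s(a)u)\psi(\ell(u))\,du .$$
We say that $\Phi$ and $W$ *match* if $\mathbf O\Phi=\mathbf OW$ on $T$.

**Singular orbits.** Each orbit of $N$ on $X$, or of $N^-\times N$ on $G$, contains a unique monomial matrix. An orbit is *relevant* if the character is trivial on its stabilizer. On both sides the relevant representatives are
$$o=\mathrm{diag}(z_1\iota_{n_1},\dots,z_r\iota_{n_r}),\qquad z_i\in F^\times,$$
where $\iota_m$ is the antidiagonal permutation matrix [J3, O]. Let $I(o,\Phi)$ and $J(o,W)$ be the unnormalized orbital integrals at $o$ and $s(o)$. Their measures come from rational volume forms independent of the $z_i$.

We use the standard fact that an equivariant distribution vanishes if, on an invariant open set, it is supported on irrelevant orbits ([BZ, §6], [Sh], [AG]).

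## 3. The row operator

For $\Omega\in C_c^\infty(T)$ put
$$Q\Omega(a)=\int_T|\det p|^{1/2}\sigma(p,a)\,\psi\Big(\sum_ip_i-\sum_{i<n}\frac{a_{i+1}}{p_ia_i}\Big)\Omega(pa)\,d^\times p .$$
Set $b=pa$ and integrate over $b_n,\dots,b_1$ in turn. This writes $Q$ as a product of one-variable Fourier transforms and multiplications by functions of modulus one. So $Q$ is unitary on $L^2(T)$.

**Proposition 3.1.** *On each side there is a unitary operator $\mathcal F$ on $L^2$ commuting with $\rho$. For $\beta\in C_c^\infty(F^\times)$, the operators $\beta(\det)\mathcal F^{\pm1}$ map $\mathcal S$ continuously to itself, and*
$$\mathbf O\mathcal F^{\pm1}=Q^{\pm1}\mathbf O .$$

*Proof.* Steps 1 and 2 construct $\mathcal F$ and prove $\mathbf O\mathcal F=Q\mathbf O$ on $\mathcal S^\circ$. Step 3 extends the identity.

**Step 1: symmetric matrices.** Put $m=n(n-1)/2$. For $x$ equivalent to the diagonal form $a$, put
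$$\mu(x)=\prod_i\mu(a_i),\qquad\epsilon(x)=\gamma(1)^{-m}\mu(x)^{1-n}\sigma(a,a).$$
These are invariants of the quadratic form. Define
$$\mathcal F\Phi(x)=\epsilon(x)|2|^{m/2}\int_{\mathrm{Sym}_n}\Phi(y)\,|\det xy|^{-(n+1)/4}\psi(\operatorname{tr}x^{-1}y)\,dy .$$
This is a Fourier transform followed by inversion. It is unitary and equivariant, and has the stated mapping property.

Let $\Phi\in\mathcal S^\circ$. Write $x=a\cdot u$, $y=b\cdot u'$ and $r=u'u^{-1}$. Then $dy=\prod|b_i|^{n-i}db\,du'$ and
$$\operatorname{tr}x^{-1}y+2\ell(u)=2\ell(u')+\sum_i\frac{b_i}{a_i}+\sum_{i<j}\frac{b_i}{a_j}r_{ij}^2-2\ell(r).$$
The $r$-integral is a nondegenerate Gaussian. As a limit over dilated cutoffs it converges uniformly on the support of $\Phi$, to
$$\psi\Big(-\sum_{i<n}a_{i+1}/b_i\Big)\prod_{i<j}\gamma(a_jb_i)\,|2b_i/a_j|^{-1/2}.$$
With $p=b/a$ we have
$$\prod_{i<j}\gamma(a_jb_i)=\frac{\nu(b)\,\sigma(p,a)}{\epsilon(a)\,\nu(a)},\qquad \prod_{i<j}|b_i/a_j|^{-1/2}=\delta^{-1/4}(ab)\,|\det p|^{-(n-1)/4}.$$
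Hence $\mathbf O\mathcal F\Phi=Q\mathbf O\Phi$.

**Step 2: the cover.** Let $Y\subset G$ be the closed set defined by $y_{i,i+1}=1$ and $y_{ij}=0$ for $j>i+1$. Let $r_i$ be the block $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in positions $i,i+1$. Row and column operations write each $y\in Y$ as $\bar u\,e_n(d)\,r_{n-1}\cdots r_1\,\bar u'$. Put
$$\tilde y=\bar u\,e_n(d)\,s(r_{n-1})\cdots s(r_1)\,\bar u'.$$
This is well defined because unipotent lifts are compatible with conjugation. Define
$$\mathcal FW_f(g)=\int_Y|\det y|^{-n/2}\psi(\operatorname{tr}y)f(\tilde yg)\,dy .\tag{3.1}$$
Since $\operatorname{tr}(\bar uy)=\operatorname{tr}(y\bar u)=\operatorname{tr}y+\ell(\bar u)$, this is equivariant and depends only on $W_f$. Its formal adjoint $\mathcal F^*$ is given by the same integral with $\bar\psi$ and $\tilde y^{-1}$.

Let $L(p)\in Y$ be the upper bidiagonal matrix with diagonal $p$. We claim that $\widetilde{L(p)}=s(L(p))$. Put $P_i=p_1\cdots p_i$, and let $y_i$ be the block
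$$\begin{pmatrix}P_i&1\\0&P_i^{-1}\end{pmatrix}=\begin{pmatrix}1&0\\P_i^{-1}&1\end{pmatrix}r_i\begin{pmatrix}1&0\\P_i&1\end{pmatrix}$$
in positions $i,i+1$. By (2.1) this identity also holds for the lifts by $s$. The product $e_n(P_n)s(y_{n-1})\cdots s(y_1)$ lies over $L(p)$. It equals $\widetilde{L(p)}$ because the word $r_{n-1}\cdots r_1$ is reduced. It equals $s(L(p))$ because $s(y_i)\in e_{i+1}(P_i^{-1})e_i(P_i)N$. This proves the claim.

Almost every $y$ is of the form $\bar uL(p)$, and $dy=\prod|p_i|^{n-i}dp\,d\bar u$. So
$$\mathcal FW(g)=\int_T|\det p|^{1/2}\delta^{1/2}(p)\,\psi(\operatorname{tr}p)\,W(s(L(p))g)\,d^\times p.\tag{3.2}$$
Now $s(L(p))s(a)=\sigma(p,a)s(pa)u$ with $\ell(u)=\sum a_{i+1}/(p_ia_i)$. This gives $\mathbf O\mathcal F=Q\mathbf O$ on $\mathcal S^\circ$, all integrals being over compact sets.

For unitarity, use the factorization
$$s(L(p))=e_n(p_n)\,u_{n-1}\,e_{n-1}(p_{n-1})\cdots u_1\,e_1(p_1),\qquad u_i=1+E_{i,i+1}.$$
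On genuine $L^2$ functions on $\tilde TN$, it writes (3.2) as a product of left translations and $n$ Fourier transforms, one along each subgroup $e_i(F^\times)$. These $n$ transforms are the vertices of the row. So $\mathcal F|_{\mathcal S^\circ}$ extends to a unitary operator. By adjunction against $\mathcal S^\circ$, this operator and its inverse are given on $\mathcal S$ by the integrals above.

It remains to prove rapid decrease at $t\in T$, with $\det t$ in a compact set. The integral (3.1) is $O(\|t\|^C)$ with $C$ independent of $f$. Equivariance under $N^-$ then gives rapid decrease as any $|t_{i+1}/t_i|\to\infty$.

The substitution $y\mapsto e_n(c)y$, for $c$ near $1$, preserves $Y$, respects the lifts, and adds $(c-1)y_{nn}$ to the trace. Integrating by parts in $c$ (averaging, if $F$ is nonarchimedean) gains any power of $(1+|y_{nn}|)^{-1}$. The last column of $yt$ shows that $1+|y_{nn}|\gg|t_n|^{-1}\|(yt)^{-1}\|^{-1}$. So we also have rapid decrease as $t_n\to0$, and together these bounds suffice. For $\mathcal F^*$, use $y\mapsto ye_1(c)$ and the first row of $t^{-1}y$ to get rapid decrease as $t_1\to\infty$.

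**Step 3: a Parseval identity.** Let $\Xi$ be Harish-Chandra's function on $G$. Both spaces carry a positive $K$-invariant function $\omega$ with $\int_K\omega(xkg)dk=\omega(x)\Xi(g)$. On $N^-\backslash G$ take $\omega(tk)=\delta^{-1/2}(t)$. On $X$ take $\omega(x_0\cdot g)=\int_{O_{x_0}}\Xi(hg)dh$. This integral converges: in the Cartan decomposition of $O_{x_0}$ the density is $\ll\prod|t_i|^{n-2i}$, while $\Xi\ll\prod|t_i|^{-(n+1-2i)+\varepsilon}$. Schur's test now gives
$$|\langle\rho(g)\phi,\phi'\rangle|\le\Xi(g)\|\phi\|\|\phi'\|\quad\text{for $K$-invariant }\phi,\phi'\in L^2.\tag{3.3}$$
Hence $\langle\rho(g)|\phi|,|\phi'|\rangle\ll\Xi(g)$ for all $\phi,\phi'\in\mathcal S$, and both $L^2$ spaces are tempered.

Next, $\Xi$ is integrable over $N'=[N,N]$ [SV, §6.3]. The following argument covers every $F$. With $\omega$ as on $N^-\backslash G$, the function $\Xi(g)$ is a multiple of $\int_N\omega(ug)\omega(u)du$. By monotone convergence and Plancherel, $\int_{N'}\Xi$ is a multiple of $\lim_{\varepsilon\downarrow0}\int|j_\varepsilon(\alpha)|^2d\alpha$, where
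$$j_\varepsilon(\alpha)=\int_N\omega(u)^{1+\varepsilon}\psi\Big(\sum\alpha_iu_{i,i+1}\Big)du$$
is a Jacquet integral. The standard majorization of Whittaker functions ([CS], [J4]) gives $|j_\varepsilon(\alpha)|\ll\prod|\alpha_i|^{-1/4}(1+|\alpha_i|)^{-1}$ uniformly for small $\varepsilon$. So the limit is finite.

Let $\mathbf O^\alpha$ denote $\mathbf O$ with $\ell(u)$ replaced by $\sum\alpha_iu_{i,i+1}$. By the last two paragraphs, integrating $\phi\in\mathcal S$ over $N'$ gives an $L^2$ function on $T\times N/N'$. By Plancherel on $N/N'$, the function
$$u\mapsto\int_{N'}\langle\rho(u'u)\phi,\phi'\rangle\,du'$$
is the Fourier transform of the integrable function $\alpha\mapsto\langle\mathbf O^\alpha\phi,\mathbf O^\alpha\phi'\rangle$.

The latter function is continuous at $\alpha=(1,\dots,1)$. Indeed, moving $\alpha$ amounts to applying $\rho(t)$ for $t\in T$ near $1$, up to a scalar and a translation of $T$. So $t\mapsto\mathbf O\rho(t)\phi\in L^2(T)$ is locally square integrable, together with all its derivatives. It is continuous by Sobolev's lemma, or locally constant if $F$ is nonarchimedean.

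Thus $\mathbf O\mathcal S\subset L^2(T)$, and $\langle\mathbf O\phi,\mathbf O\phi'\rangle$ depends only on the function $u\mapsto\langle\rho(u)\phi,\phi'\rangle$. Inserting cutoffs in $\det$, we obtain
$$\langle\mathbf O\mathcal F\phi,\mathbf O\phi'\rangle=\langle\mathbf O\phi,\mathbf O\mathcal F^{-1}\phi'\rangle .$$
Taking $\phi\in\mathcal S^\circ$ gives $\mathbf O\mathcal F^{-1}=Q^{-1}\mathbf O$ on $\mathcal S$. Then taking $\phi$ arbitrary gives $\mathbf O\mathcal F=Q\mathbf O$. ∎

For nonarchimedean $F$, Step 3 also shows that
$$\|\mathbf O\phi\|\le C\|\phi\|\qquad\text{for $K$-invariant }\phi.\tag{3.4}$$

## 4. Proof of Theorem B

We use induction on $n$, the case $n=1$ being trivial. Part (1) asserts that matching implies
$$J(o,W)=\Delta(o)I(o,\Phi)$$
for all relevant $o$. For rational $o$, almost all $\Delta_v(o)$ are $1$ and their product is $1$.

**Descent.** Fix $0<i<n$. Let $U_i$ be the unipotent radical of the standard parabolic of type $(i,n-i)$, and $\delta_i$ its modulus character. The open set $\{d_i\ne0\}$ is $X_i\times X_{n-i}\times U_i$ in $X$, and $U_i^-\times G_i\times G_{n-i}\times U_i$ in $G$.

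Suppose $d_i$ stays in a compact subset of $F^\times$ on the supports of $\Phi$ and $f$. Integrating over the unipotent factors against the characters gives test functions $\Phi^M(x',x'')$ and $f^M(\tilde g''\tilde g')$ on the two blocks. We have $s(a)=s(a'')s(a')$ and $\nu(a)=\nu(a')\nu(a'')\mu(a')^{n-i}$. Therefore $\Phi$ matches $W_f$ exactly when
$$\delta_i^{1/4}\mu(x')^{n-i}\Phi^M\quad\text{and}\quad\delta_i^{1/2}f^M$$
match on the product of the blocks.

**Part (1).** Multiplying both functions by a cutoff in $d_i$ preserves matching. Applying the induction hypothesis in each block in turn proves (1) for $o=\mathrm{diag}(o',o'')$, with
$$\Delta(o)=\Delta(o')\Delta(o'')\mu(o')^{n-i}\delta_i^{-1/4}(o).\tag{4.1}$$

It remains to treat $o=z\iota_n$. Put $o_b=\mathrm{diag}(z\iota_{n-1},b)$ and
$$\Sigma_z=\{y:\ y_{ij}=0\text{ for }i+j<n,\quad y_{ij}=z\text{ for }i+j=n\}.$$
On either side, the invertible elements of $\Sigma_z$ form the union of the orbits of the $o_b$. Lebesgue measure on $\Sigma_z$ is $db$ times the orbit measure, up to a factor independent of $b$. We claim that
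$$I(o,\mathcal F\Phi)=c_X(z)\int|b|^{-(n+1)/4}I(o_b,\Phi)\,db,\qquad J(o,\mathcal FW)=c_G(z)\int|b|^{-n/2}J(o_b,W)\,db.\tag{4.2}$$

On $X$, use the coordinate $\eta=x^{-1}$. The orbit of $o$ becomes the affine space
$$L_z=\{\eta_{ij}=0\text{ for }i+j>n+1,\quad\eta_{ij}=1/z\text{ for }i+j=n+1\},$$
with character $\psi(-z\sum_{i+j=n}\eta_{ij})$. Fourier inversion turns the integral over $L_z$ into an integral over $\Sigma_z$ against $\psi(z^{-1}\sum_{i+j=n+1}y_{ij})$. At $y=o_b\cdot u$ this character equals $\psi(2\ell(u))$. This gives the first formula.

On $\tilde G$ we have $J(o,\mathcal FW)=\mathcal FW(s(o))$ and $Yo=\Sigma_z\cap G$. The second formula is then (3.1). The sign relating the lifts is independent of $b$, because on both of them $b$ enters through a left factor in $e_n(F^\times)$.

The constants $c_X(z)$ and $c_G(z)$ are products of Weil indices, cocycle values and powers of absolute values. Their arguments lie in $\mathbb Q(z)$ and do not depend on $F$, so they satisfy the product formula. By (4.1), $\Delta(o_b)=\Delta(o_1)|b|^{(n-1)/4}$. Hence (4.2) proves the desired identity for $(\mathcal F\Phi,\mathcal FW)$ whenever $\Phi$ and $W$ match, with $\Delta(o)=\Delta(o_1)c_G(z)/c_X(z)$.

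Apply this to the matching pair $(\beta_j\mathcal F^{-1}\Phi,\ \beta_j\mathcal F^{-1}W)$. Here the $\beta_j$ are cutoffs in $|\det|$, equal to $1$ on an exhausting sequence of compact sets, with uniformly bounded derivatives. On $X$ we pass to the limit by dominated convergence on $\Sigma_z$. On $\tilde G$,
$$\mathcal F\beta_j\mathcal F^{-1}W\to W\tag{4.3}$$
in $L^2$ with all derivatives, hence locally uniformly with all derivatives. This proves (1).

**Part (2).** Let $\xi$ be a functional on $\mathcal S$, continuous if $F$ is archimedean, that kills every function having a match. We must show $\xi=0$. We may multiply $\xi$ by a cutoff in $\det$.

Functions with zero orbital integrals match $0$, so $\xi$ is equivariant. By descent and induction, $\xi$ vanishes on each open set $\{d_i\ne0\}$ with $i<n$. It is therefore supported on the relevant orbits with $d_1=\dots=d_{n-1}=0$. These are the orbits of $z\iota_n$, and here $z$ lies in a compact set $C\subset F^\times$.

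By Proposition 3.1, $\xi\circ\mathcal F$ also kills every function having a match. So it vanishes where $d_{n-1}\ne0$. Note that $d_{n-1}=\pm z^{n-1}\neq0$ on the closed set $\Sigma_C=\bigcup_{z\in C}\Sigma_z$.

On $\tilde G$, the distribution $\xi$ has compact support modulo $N^-$. By (3.1), $\xi\circ\mathcal F$ is supported in $\Sigma_C$, so it is zero. Then (4.3) gives $\xi=0$.

On $X$, absorb the invariant factors of $\mathcal F$ into $\xi$ and regard $\xi$ as a tempered distribution in $\eta\in\mathrm{Sym}_n$. It is supported in the linear span $L$ of the $L_z$. Along each $L_z$ it is a multiple of the character above if $F$ is nonarchimedean. If $F$ is archimedean, expand $\xi$ in derivatives normal to $L$. Each coefficient is obtained from $\xi$ by a polynomial differential operator, and $\mathrm{Lie}(N)$ acts locally nilpotently on such operators. So along the $L_z$ each coefficient is a polynomial times that character.

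In either case the Fourier transform $\hat\xi$ is supported in $\Sigma_C$, hence in $\Sigma_C\cap\{\det=0\}$. Since $\eta_{nn}=0$ on $L$, the distribution $\hat\xi$ is polynomial in $y_{nn}$ (constant, if $F$ is nonarchimedean). Its support is thus stable under translation in $y_{nn}$. But $\det$ is a nonconstant affine function of $y_{nn}$ on $\Sigma_C$. So $\hat\xi=0$. ∎

## 5. Fusion and the proof of Theorem C

Let $F$ be $p$-adic with $p$ odd and residue cardinality $q$, and let $\psi$ have conductor $\mathfrak o$. The basic functions are $\Phi_0=1_{X(\mathfrak o)}$ and the $K$-invariant function $W_0$ supported on $N^-\tilde K$ with $W_0(1)=1$.

Let $\mathcal A=\mathbb C[Z_1^{\pm1},\dots,Z_n^{\pm1}]$ act on functions on $T$ by $Z^\lambda\Omega(a)=\Omega(a\varpi^{2\lambda})$. Put $\mathcal H=\mathcal A^{S_n}$. Through the Satake isomorphisms of $G$ and $\tilde G$ [FK], $\mathcal H$ acts on $K$-fixed vectors on both sides. Let $R$ be the version of $\mathbf O$ with trivial character of $N$. By definition of the Satake transform,
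$$R\rho(h)\phi=h\,R\phi\qquad(h\in\mathcal H,\ \phi\in\mathcal S^K).$$
Theorem C says that $\rho(h)\Phi_0$ matches $\rho(h)W_0$.

Call $a\in T$ *dominant* if $|a_1|\ge\dots\ge|a_n|$, and *deep* if all $|a_i/a_{i+1}|$ are sufficiently large. Put $\mathrm{ht}(a)=\sum_i\log_q|d_i(a)|$. Apply these notions to $\lambda\in\mathbb Z^n$ through $\varpi^{-\lambda}$. Let $1_a$ be the indicator function of $aT(\mathfrak o)^2$.

**Lemma 5.1.** *Let $0\ne\phi\in\mathcal S^K$. Then $R\phi\ne0$, the height attains a maximum $m$ on its support, and $\mathbf O\phi=R\phi$ where $\mathrm{ht}\ge m$. For either basic function, $R\phi=1_{T(\mathfrak o)}$ where $\mathrm{ht}\ge0$.*

*Proof.* Let $\|x\|_i$ be the largest absolute value of an $i\times i$ minor. On $N^-\backslash G$ use only minors from the first $i$ rows. At the point $(a,u)$ of the open cell, $\|x\|_i\ge|d_i(a)|$. Equality for all $i$ forces $u\in N(\mathfrak o)$, since $d_i(a)u_{ij}$ is such a minor. Every $K$-orbit contains a diagonal point with equality.

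Let $m$ be the maximum of $\sum\log_q\|x\|_i$ on the support of $\phi$. For $\mathrm{ht}(a)\ge m$, both integrals reduce to $N(\mathfrak o)$ and equal the same nonzero multiple of $\phi(a)$. All the claims follow. ∎

Define
$$h_0=\prod_{i\ne j}(1-q^{-1}Z_i/Z_j)\in\mathcal H.$$
It has a unique monomial of greatest height, so $\rho(h_0)$ is injective on $\mathcal S^K$.

**Lemma 5.2.** *If $\Phi\in\mathcal S_X^K$ and $d_i(x)=0$, then for all $g\in G$,*
$$\int_{(U_i\cap O_x)\backslash U_i}(\rho(h_0)\Phi)(x\cdot ug)\,du=0 .$$

*Proof.* Let $\Psi(g)$ be the same integral for $\Phi$. The span of the first $i$ basis vectors has a radical $V_1$ of dimension $r>0$. Move $x$ by the parabolic so that $F^n=V_1\oplus V_2\oplus V_3\oplus V_4$ in the standard basis, where $V_1\oplus V_2$ is that span, $V_4$ is isotropic and dual to $V_1$, and $V_2$, $V_3$, $V_1\oplus V_4$ are mutually orthogonal.

The function $\Psi$ is left invariant under $U_i$ and under the unipotent radical of the stabilizer of $V_1$ in $O_x$. Together these generate the unipotent radical of the four-block parabolic $P$.

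The element $(m,1,1,{}^tm^{-1})\in O_x$ has modulus $|\det m|^n$ on $U_i$ and $|\det m|^{r-1}$ on $U_i\cap O_x\cong\wedge^2V_1$. On this element $\delta_P^{1/2}=|\det m|^{n-r}$. So on the Levi factor
$$(\delta_P^{-1/2}\Psi)(g_1,g_2,g_3,g_4)=|\det g_1|\,\Psi'({}^tg_4g_1,g_2,g_3),$$
with $\Psi'$ bi-invariant under $GL_r(\mathfrak o)$ in its first variable.

Left and right Hecke operators agree on bi-invariant functions. Hence a symmetric polynomial in $qZ_1,\dots,qZ_r$ acts on this function as the same polynomial in $Z_{n-r+1},\dots,Z_n$. The resultant of these two sets of variables therefore acts by zero. It divides $h_0$. ∎

For dominant $\lambda$ put $\theta_\lambda=\delta^{-1/2}(t)\,e_{N(\mathfrak o)}\rho(t)$. Here $e_H$ is averaging over $H$, and $t=\varpi^\lambda$ on $X$, $t=s(\varpi^{2\lambda})$ on $\tilde G$. Then $R\theta_\lambda=Z^\lambda R$.

Let $\phi$ lie in $\rho(h_0)\mathcal S_X^K$ or in $\mathcal S_G$. Its restriction to each $\{d_i=0\}$ is zero in the $N$-coinvariants. On $X$ this follows from Lemma 5.2. On $\tilde G$ it holds because the stabilizer in $N$ of any such point acts through a nontrivial character. So averaging over a large compact subgroup of $N$ moves $\phi$ into $\mathcal S^\circ$. For deep $\lambda$ it follows that $\theta_\lambda\phi$ is $N(\mathfrak o)$-invariant with compact support in $T\times N(\mathfrak o)$. In particular
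$$\mathbf O\theta_\lambda\phi=Z^\lambda R\phi,\qquad\text{and $R\phi$ has compact support}.\tag{5.1}$$

### Fusing two rows

Let $\Lambda=F^\times/\mathfrak o^{\times2}$. For $d\in\Lambda$ put $\mathcal F_d=\sum_{e\in\Lambda}1_{e}(\det)\,\mathcal F\,1_{ed}(\det)$, and define $Q_d$ likewise. The operators $\mathcal F_d$ and their adjoints preserve $\mathcal S$ and commute with $\rho$. Define the finite sums
$$\mathcal D_m=\sum_{dd'=\varpi^{2m},\ |d|,|d'|\le q^n}\gamma(d)^{-1}|d|^{-1/2}\mathcal F_d\mathcal F_{d'} .$$
Let $D_m$ be the same expression in the $Q_d$. Define $g_m\in\mathcal H$ by the Laurent expansion
$$\sum_mg_my^m=\prod_{i=1}^n\frac{1-q^{-1}(yZ_i)^{-1}}{1-yZ_i}.$$

**Lemma 5.3.** *For fixed $m$ and deep $a$, we have $D_m1_a=g_m1_a$.*

*Proof.* The value $Q_d1_a(x)$ is a multiple of
$$\prod_i\int_{\mathfrak o^{\times2}}\psi(p_ic-r_i/c)\,dc,\qquad p_i=a_i/x_i,\quad r_i=x_{i+1}/a_i,\quad r_n=0.$$
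A factor with $|p_i|>q$ vanishes unless $|p_i|=|r_i|$, that is, unless $|p_ip_{i+1}|=|a_{i+1}/a_i|$. For deep $a$, such an index would make $|\det p|<|d|$. So all $|p_i|\le q$. The $p_i$ are then also bounded below, and all $r_i\in\mathfrak o$. Thus, on such functions $\Omega$,
$$Q_d\Omega(x)=|d|^{1/2}\sum_{p\in\Lambda^n,\ \det p=d}\sigma(p,x)\prod_iw(p_i)\ \Omega(px).$$
Here $w(p)=\int_{p\mathfrak o^{\times2}}\psi\,d^\times t$, that is,
$$w(p)=\begin{cases}\tfrac12(1-q^{-1})&|p|\le1,\\ \tfrac12(q^{-1/2}\gamma(p)-q^{-1})&|p|=q,\\ 0&|p|>q.\end{cases}$$
Up to normalization, the first two cases generate the scattering coefficients $\tau^1$ and $\tau^2$ of [Fr] for $n_Q=2$.

First fuse two vertices. Put $w'(p)=\gamma(p)^{-1}|p|^{-1/2}w(p)$. The characters of $\Lambda$ with value $z$ at $\varpi$ give the following transforms.

| Character | $\hat w$ | $\hat w'$ |
|---|---|---|
| unramified | $\dfrac{1-q^{-1}z^{-1}}{1-z}$ | $\dfrac{(1-z)(1+q^{-1}z^{-1})}{1-qz^2}$ |
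| ramified | $\dfrac{\gamma(\varpi)}{q^{1/2}z}$ | $\dfrac{q^{1/2}z}{\gamma(\varpi)}\cdot\dfrac{1-q^{-2}z^{-2}}{1-qz^2}$ |

Both products equal $(1-q^{-2}z^{-2})/(1-qz^2)$. So $w'*w$ is supported on the squares $\varpi^{2\mathbb Z}$, with this generating function.

Now compose two rows, with outer variable $p$, inner variable $p'$ and $c=pp'$. Since $\gamma(\det p)=\sigma(p,p)\prod\gamma(p_j)$,
$$\gamma(\det p)^{-1}\sigma(p,x)\sigma(p',px)=\sigma(c,x)\prod_j\gamma(p_j)^{-1}(c_1\cdots c_{j-1},p_j).$$
Fix $c$ and sum over $p_1,p_2,\dots$ in order. The first sum is $(w'*w)(c_1)$, which forces $c_1$ to be a square. This removes the symbol from the second sum, which forces $c_2$ to be a square, and so on along the row. What remains is
$$\sum_c|\det c|^{1/2}\prod_j(w'*w)(c_j)\,\Omega(cx),\qquad\det c=\varpi^{2m}.$$
Substituting $z^2=q^{-1}yZ_j$ identifies this with $g_m\Omega(x)$. ∎

**Proposition 5.4.** *On both sides, $\mathcal D_m=\rho(g_m)$ on $\mathcal S^K$.*

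*Proof.* Let $\phi\in\rho(h_0)\mathcal S^K$ and let $\lambda$ be deep. By (5.1), Proposition 3.1 and Lemma 5.3,
$$Z^\lambda R\mathcal D_m\phi=\mathbf O\mathcal D_m\theta_\lambda\phi=D_mZ^\lambda R\phi=Z^\lambda R\rho(g_m)\phi .$$
Now use the injectivity of $R$ and $\rho(h_0)$ on $\mathcal S^K$. ∎

Up to a monomial, the series $\sum g_my^m$ is $\prod(1-qyZ_i)/(1-yZ_i)$. Taking logarithms shows that the $g_m$ and $(Z_1\cdots Z_n)^{\pm1}$ generate $\mathcal H$. The last element acts by central translation.

For each $h\in\mathcal H$ fix an expression in these generators. It defines a $\rho$-equivariant operator $\mathcal D_h$ on each side, equal to $\rho(h)$ on $\mathcal S^K$. It also defines one bounded operator $D_h$ on $L^2(T)$ with
$$\mathbf O\mathcal D_h=D_h\mathbf O,\qquad\mathbf O\mathcal D_h^*=D_h^*\mathbf O$$
on both sides.

### Proof of Theorem C

Put $E_h=\mathbf O\rho(h)\Phi_0-\mathbf O\rho(h)W_0=D_hE_1$. We show that $E_1$ is orthogonal to both $\mathbf O\Phi_0$ and $\mathbf OW_0$.

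**(a) Properties of $E_h$.** By temperedness and (3.4), $\|E_h\|\le C\sup_{|Z_i|=1}|h|$. So $E_h$ is defined for all continuous symmetric $h$ on the compact torus. With a bar denoting complex conjugation there,
$$D_g^*E_h=E_{\bar gh}\qquad(g\in\mathcal H).$$
By Lemma 5.1, if every monomial of $h\in\mathcal H$ has height at most $m$, then
$$E_h(x)=0\quad\text{for }\mathrm{ht}(x)\ge2m.\tag{5.2}$$

For dominant $\lambda$, expand the identity $\prod_{w\in S_n}(1-Z^{\lambda-w\lambda})=0$ as
$$1=\sum_{j\ge1}b_jZ^{j\lambda},\qquad b_j\in\mathcal H.\tag{5.3}$$
Every monomial of $\bar b_j$ has height at most $j\,\mathrm{ht}(\lambda)$.

**(b) Iwahori vectors on $X$.** Let $\mathcal I$ be the upper Iwahori subgroup. We use the following standard facts [HKP]. The $\theta_\lambda$ extend to an action of $\mathcal A$ on $\mathcal I$-fixed vectors. In this action $\mathcal H$ is central and extends the spherical Hecke action. Put
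$$\mathrm S(f)=\sum_{w\in S_n}w\Big(f\big/\prod_{i<j}(1-Z_j/Z_i)\Big),\qquad c=\prod_{i<j}(1-q^{-1}Z_j/Z_i).$$
Let $\Phi$ be $K$-fixed, $f\in\mathcal A$, and $\xi$ a Whittaker functional for our character. The formulas of Casselman–Shalika and Macdonald state that
$$\xi(f\Phi)=\xi(\mathrm S(f)\Phi),\qquad e_Kf\Phi=C_0\,\mathrm S(cf)\Phi,\qquad C_0\neq0.\tag{5.4}$$
They are usually stated for dominant monomials and extend to all $f$ by (5.3).

An irreducible Iwahori-spherical representation on which $h_0\ne0$ is a full principal series, hence spherical. By the Nullstellensatz, a power $h_0^l$ lies in the two-sided ideal generated by $e_K$. So $h_0^l\mathcal S_X^{\mathcal I}\subset\mathcal A\mathcal S_X^K$. On the latter space $\mathcal D_g$ acts as $g$. Define
$$\xi_h(\Psi)=\langle\mathbf O(h_0^l\Psi),E_{\bar h/h_0^l}\rangle\qquad(\Psi\in\mathcal S_X^{\mathcal I}).$$
This makes sense because $h_0>0$ on the compact torus. By (a) and (5.4),
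$$\xi_h(g\Psi)=\xi_{gh}(\Psi)\quad(g\in\mathcal H),\qquad\xi_h(e_K\Psi)=C_0\,\xi_h(c\Psi).\tag{5.5}$$

Let $a$ be dominant and $\kappa\in\mathcal I$. The Cauchy–Binet formula gives $d_i(a\cdot\kappa)\in d_i(a)\mathfrak o^{\times2}$. As in Lemma 5.1, it follows that $a\cdot\mathcal I=a\cdot T(\mathfrak o)N(\mathfrak o)$. Let $\Phi_a$ be the multiple of the indicator function of this set with $\mathbf O\Phi_a=1_a$.

The functions $e_K\Phi_a$ span $\mathcal S_X^K$. Also $Z^\lambda\Phi_a=\Phi_{a\varpi^{-2\lambda}}$ when both indices are dominant. For deep $a$, Lemma 5.3 gives $\mathbf O(h_0^l\Phi_a)=D_{h_0^l}1_a$. Therefore
$$\xi_h(\Phi_a)=\langle1_a,E_{\bar h}\rangle\quad\text{for deep }a,\tag{5.6}$$
and the required depth does not depend on $h$.

**(c) All $\xi_h$ vanish.** Let $a$ be dominant and $\eta$ a sum of positive roots, possibly zero. For deep $\lambda$, equations (5.3), (5.5) and (5.6) give
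$$\xi_1(Z^\eta\Phi_a)=\sum_j\langle1_{a\varpi^{-2\eta-2j\lambda}},E_{\bar b_j}\rangle .$$
If $|\det a|\ne1$, each term vanishes by comparing determinants. Otherwise $\mathrm{ht}(a)\ge0$, and each term vanishes by (5.2).

Near the compact torus we have a convergent expansion over such $\eta$,
$$c/h_0=\prod_{i<j}(1-q^{-1}Z_i/Z_j)^{-1}=\sum_\eta c_\eta Z^\eta .$$
Write the partial sums in a fixed basis of $\mathcal A$ over $\mathcal H$. Their coefficients are given by divided differences, so they converge uniformly on the torus. Hence
$$\xi_{1/h_0}(e_K\Phi_a)=C_0\,\xi_{1/h_0}(c\Phi_a)=C_0\sum_\eta c_\eta\,\xi_1(Z^\eta\Phi_a)=0 .$$
So $\xi_{g/h_0}$ vanishes on $\mathcal S_X^K$ for every $g\in\mathcal H$. By Stone–Weierstrass, every $\xi_h$ does. By (5.4) and (5.5), every $\xi_h$ then vanishes on all of $\mathcal S_X^{\mathcal I}$. Thus every $E_h$ is orthogonal to $\mathbf O\Phi_0$, and to $1_a$ for deep $a$.

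**(d) The cover.** We claim that $W_0=\sum_j\mathcal D_{b_j}\theta_{j\lambda}W_0$. The difference of the two sides is $\mathcal I$-fixed, and $R$ kills it by (5.3). By the discussion of (5.1), $\theta_{\lambda'}$ kills it for deep $\lambda'$. But $\theta_{\lambda'}$ is injective on $\mathcal I$-fixed vectors, since it is a standard, hence invertible, element of the genuine pro-$p$ Iwahori–Hecke algebra [GGK]. This proves the claim.

For deep $\lambda$, (5.1) shows that $\mathbf O\theta_{j\lambda}W_0$ is a combination of functions $1_a$ with $a$ deep. So by (c),
$$\langle\mathbf OW_0,E_1\rangle=\sum_j\langle\mathbf O\theta_{j\lambda}W_0,E_{\bar b_j}\rangle=0 .$$
Hence $E_1=0$, and $E_h=D_hE_1=0$. ∎

## 6. Proof of Theorem A

Fix a nontrivial character $\psi$ of $k\backslash\mathbb A$. Let $A\cong\mathbb R_{>0}$ be the positive scalars at infinity; they lift to the centre of $\tilde G(\mathbb A)$. After twisting by a power of $|\det|$, we may take our cuspidal representations to be trivial on $A$.

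Let $S$ be a finite set of places containing the archimedean and dyadic places and those where $\psi$ ramifies. Put $\mathcal H^S=\bigotimes_{v\notin S}\mathcal H_v$. For factorizable $\Phi$ and $W=W_f$ that are basic almost everywhere, define
$$\Theta_\Phi(g)=\int_A\sum_{x\in X(k)}\Phi(x\cdot zg)\,dz,\qquad P_W(g)=\int_A\sum_{\gamma\in N^-(k)\backslash G(k)}W(\gamma z^2g)\,dz .$$
Let $\mathcal W$ and $\tilde{\mathcal W}$ denote integration over $N(k)\backslash N(\mathbb A)$ against $\psi(2\ell)$ and $\psi(\ell)$ respectively.

Before integration over $A$, the quantities $\mathcal W(\Theta_\Phi)$ and $\tilde{\mathcal W}(P_W)$ unfold to the absolutely convergent sums $\sum_oI(o,\cdot)$ and $\sum_oJ(o,\cdot)$ over rational relevant orbits. Suppose $\Phi$ and $W$ match at the places of $S$ and are basic elsewhere. Theorems B(1) and C give
$$\mathcal W(\rho(h)\Theta_\Phi)=\tilde{\mathcal W}(\rho(h)P_W)\qquad(h\in\mathcal H^S).\tag{6.1}$$

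The Poincaré series $P_W$ decreases rapidly with all its derivatives. The series $\Theta_\Phi$ need not be square integrable, but one Hecke operator repairs this. Fix $v_0\notin S$ and regard $h_0$ as an element of $\mathcal H_{v_0}$.

**Lemma 6.1.** *The function $\Theta=\rho(h_0)\Theta_\Phi$ decreases rapidly with all its derivatives, with bounds continuous in $\Phi$.*

*Proof.* Counting lattice points shows that $\Theta$ has uniform moderate growth. Let $g=ut\kappa$ lie in a Siegel set, with $|\det g|=1$, and choose $i$ with $|t_i/t_{i+1}|$ maximal. By [MW2, I.2.10], $\Theta$ differs from its constant term along $U_i$ by a rapidly decreasing function on this region.

In the constant term, the orbits with $d_i(x)=0$ contribute nothing, by Lemma 5.2 at $v_0$. For the other $x$ and any $u'\in N(\mathbb A)$, the product formula gives
$$|d_i(x\cdot u't)|_{\mathbb A}=|t_1\cdots t_i|^2\gg\|t\|^\varepsilon$$
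for some $\varepsilon>0$. Since $\Phi$ is a Schwartz function, these terms decrease rapidly. The same argument applies to derivatives. ∎

**Isolating an eigenvalue.** Let $\chi$ be a Hermitian character of $\mathcal H^S$. Let $\Pi_\chi$ and $\tilde\Pi_\chi$ be the projections onto its eigenspaces in the $K^S$-fixed parts of the two automorphic $L^2$ spaces.

Choose self-adjoint elements $b_1,b_2,\dots$ spanning $\ker\chi$, of operator norm at most $1$ on both spaces. Then $\prod_{i\le j}(1-b_i^2)^j$ tends strongly to the two projections. These operators commute with derivatives. At fixed finite level, $\mathcal W$ and $\tilde{\mathcal W}$ are continuous for a Sobolev norm. So (6.1) and Lemma 6.1 give
$$\mathcal W\big(\Pi_\chi\rho(h_0)\Theta_\Phi\big)=\chi(h_0)\,\tilde{\mathcal W}\big(\tilde\Pi_\chi P_W\big).\tag{6.2}$$

Both eigenspaces lie in the discrete spectrum. Indeed, in each continuous family of the spectral decomposition [MW2], the parameters giving $\chi$ form a null set. On $GL_n$, a residual representation has $\chi(h_0)=0$ by [MW1], while a cuspidal one has $\chi(h_0)\ne0$ by [JS].

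**From the cover to periods.** Let $\tilde\pi$ be genuine and cuspidal, with eigencharacter $\chi$. Suppose that at infinitely many places no two of its Satake parameters have ratio $q_v$. By the Fourier expansion of cusp forms, $\tilde{\mathcal W}\ne0$ on $\tilde\pi^{K^S}$ for some $S$. Choose $v_0\notin S$ with $\chi(h_0)\ne0$.

Up to a positive constant, unfolding $P_W$ gives
$$\tilde{\mathcal W}(\tilde\Pi_\chi P_{W_f})=\sum_\varphi\tilde{\mathcal W}(\varphi)\,\overline{\tilde{\mathcal W}(\rho(\iota_n)\rho(\bar f)\varphi)},$$
where $\varphi$ runs over an orthonormal basis of the eigenspace. Choose $f$ with $\rho(\iota_n)\rho(\bar f)=\rho(f_1)\rho(f_1)^*$. The sum becomes $\sum_\varphi|\tilde{\mathcal W}(\rho(f_1)\varphi)|^2$, which is positive for suitable $f_1$.

By Theorem B(2), the right side of (6.2) is therefore nonzero for some $W$ that has a match $\Phi$. Hence there are a cuspidal $\pi$ with eigencharacter $\chi$ and a form $\varphi\in\pi$ with
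$$0\ne\langle\Theta_\Phi,\varphi\rangle=\sum_{x\in X(k)/G(k)}\int_{O_x(\mathbb A)\backslash G(\mathbb A)}\Phi(x\cdot g)\int_{O_x(k)\backslash O_x(\mathbb A)}\overline{\varphi(hg)}\,dh\,dg.\tag{6.3}$$
So $\tilde\pi$ has a cuspidal lift, and this lift has a nonzero orthogonal period. Conversely, the Satake parameters of a cuspidal $\pi$ never have ratio $q_v$ [JS]. This proves the last assertion of Theorem A. With strong multiplicity one, it also proves (2)⇒(1).

**From periods to the cover.** Suppose $\varphi\in\pi$ has nonzero period over $O_x$, and let $\chi$ be the eigencharacter of $\pi$. Enlarge $S$ so that $\varphi$ is $K^S$-fixed, $x$ is unimodular outside $S$, and $S$ generates the class group. Take $\Phi_S\ge0$ supported near $x$.

A class $x'$ contributing to (6.3) is equivalent to $x$ at the places of $S$, and to a unimodular form elsewhere. Then $k(\sqrt{\det x'/\det x})$ is unramified and split at $S$, hence equal to $k$. So $x'$ is everywhere locally equivalent to $x$, and therefore equivalent to $x$ by Hasse–Minkowski. Thus (6.3) has a single term, which is nonzero if the support of $\Phi_S$ is small.

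It follows that $\Pi_\chi\rho(h_0)\Theta_\Phi$ is a nonzero smooth vector in $\pi^{K^S}$. Its Whittaker function is nonzero at some point of $G(k_S)$. After translating $\Phi_S$, the left side of (6.2) is nonzero. By Theorem B(2) we may assume that $\Phi$ has a match. So there is a genuine discrete representation $\tilde\pi$ with eigencharacter $\chi$.

It remains to show that $\tilde\pi$ is cuspidal. Suppose not, and take a parabolic that is minimal among those along which $\tilde\pi^{K^S}$ has a nonzero constant term. The normalized constant term gives a cusp form on the covering Levi subgroup, which has $r\ge2$ blocks. The Hecke algebras $\mathcal H$ of the blocks commute, and the form generates a finite-dimensional module under them. Choose a joint eigenvector.

Restrict suitable translates of this eigenvector to each block. Translating by the other blocks twists the action only by a quadratic character of $\det$, which does not affect $\mathcal H_v$ at almost all $v$. We obtain genuine cuspidal representations $\tilde\pi_1,\dots,\tilde\pi_r$ whose Satake parameters together are those of $\pi$ almost everywhere.

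No two of these parameters have ratio $q_v$. By the part already proved, each $\tilde\pi_j$ has a cuspidal lift $\pi_j$. Then the cuspidal representation $\pi$ agrees almost everywhere with $\pi_1\boxplus\dots\boxplus\pi_r$, contradicting [JS]. So $\tilde\pi$ is cuspidal, and (1)⇒(2). ∎
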